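\documentclass[10pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\HH{\mathbb H}\def\F{\mathbb F_2}
\def\G{\mathrm G_2}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}\def\SU{\mathrm{SU}}
\def\Spin{\mathrm{Spin}}\def\D{\mathcal D}\def\B{\mathcal B}\def\cH{\mathcal H}
\def\q{\mathfrak q}\def\fb{\mathfrak b}\def\eps{\epsilon}\def\vol{\mathrm{vol}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Proper Nearly Parallel $\G$-structures on Exotic Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nearly parallel $\G$-structure is proper if its metric cone has holonomy equal to $\Spin(7)$. We construct such structures on exotic seven-spheres. Each of the seven values of Milnor's invariant is taken by a homotopy sphere that carries infinitely many of them, with pairwise non-homothetic Einstein metrics. The structures are $\SO(3)$-invariant, and arise by gluing families of Taub--NUT and Atiyah--Hitchin spaces into collapsing finite quotients of the round sphere. The proof is not computer-assisted.
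\end{abstract}

\tableofcontents

\section{Introduction}

A positive three-form $\varphi$ on a seven-manifold $M$ is nearly parallel if, after rescaling and a choice of sign,
\[ d\varphi=4*_\varphi\varphi . \]
Its metric is then Einstein with $\operatorname{Ric}=6g$, and the cone over $M$ has holonomy in $\Spin(7)$. If $M$ is closed, simply connected and not round, this holonomy is $\Sp(2)$, $\SU(4)$ or $\Spin(7)$ \cite{Bar}. The first two cases are the $3$-Sasakian and Sasaki--Einstein ones, which can be studied by algebraic geometry. In the third case the structure is called \emph{proper}, and no comparable method is available.

The classical proper examples are homogeneous or come from squashing a $3$-Sasakian metric \cite{GS,FKMS}. Salamon and Singhal \cite{SS} recently found an inhomogeneous one on the Berger space by a computer-assisted shooting argument. Their numerical search on $S^7$ found nothing new, and they conjectured that their $\SO(4)$-action preserves only homogeneous solutions there. Zhou \cite{Zhou} has since constructed nearly K\"ahler structures on $S^2\times S^4$ by gluing. He also describes, without the analytic details, several families of proper nearly parallel $\G$-manifolds, all with $b_2\ge2$.

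Every homotopy seven-sphere carries Sasaki--Einstein metrics \cite{BGK}, and indeed infinitely many families of them \cite{LST}. By contrast, the only proper structure on a homotopy sphere that we know of in the literature is the homogeneous squashed $S^7$. We show that there are infinitely many, and that they occur on exotic spheres.

An oriented homotopy seven-sphere bounds a parallelisable manifold $W_0$ and is classified by $\operatorname{sign}(W_0)/8$ modulo $28$ \cite{KM}. We call the residue modulo $7$ its \emph{Milnor invariant}; up to a unit it is the invariant of \cite{Milnor}.

\medskip\noindent
\textbf{Theorem \ref{thm:main}} \textit{Every element of $\Z/7$ is the Milnor invariant of a homotopy seven-sphere carrying infinitely many proper nearly parallel $\G$-structures with pairwise non-homothetic metrics. In particular, at least three pairwise non-diffeomorphic exotic spheres have this property.}
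\medskip

The cones over these spheres are homeomorphic to $\R^8$ and have full holonomy $\Spin(7)$. The links are Einstein but not Sasakian. They belong to a family of simply connected manifolds $M_{a,b}$, indexed by coprime odd positive integers.

\medskip\noindent
\textbf{Theorem \ref{thm:existence}} \textit{If $b/a$ lies in a fixed compact subset of $(0,\infty)$ and $a$ is sufficiently large, then $M_{a,b}$ carries an $\SO(3)$-invariant proper nearly parallel $\G$-structure of volume $O(a^{-2})$.}
\medskip

We start from a lens space $S^7/\Z_{2ab}$, collapsed along a two-torus, and divide by two involutions, each of which inverts one circle of the torus. The two singular loci are replaced by families of Atiyah--Hitchin spaces, and two families of Taub--NUT spaces are inserted elsewhere. The latter make the Pontryagin number that controls $H^4$ an \emph{indefinite} quadratic function of $a$ and $b$, divided by the orders of the isotropy groups. A Pell equation then produces homotopy spheres.

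The insertion of Taub--NUT spaces into a collapsed cyclic quotient is Zhou's circle surgery \cite{Zhou}. So is the idea of moving the gluing locus to remove an obstruction, and a product filling also appears among his examples. Filling the fixed locus of a circle-inverting involution by the Atiyah--Hitchin space goes back to Sen \cite{Sen}, and was carried out on the K3 surface by Foscolo \cite{Fos}. We perturb the Cayley form of the cone by anti-self-dual forms, as Joyce does on compact manifolds \cite{Joyce}. The linear operator is then simply $*d+4$ on three-forms, and energy estimates suffice. Almost free $\SO(3)$-actions on exotic spheres with dihedral isotropy were found earlier by Grove and Ziller \cite{GZ}.

\paragraph{Organisation of the paper.} Section~\ref{sec:prelim} derives the perturbation equation and describes the local models. Section~\ref{sec:manifolds} defines $M_{a,b}$. Section~\ref{sec:approx} constructs approximate solutions, which are made exact in Section~\ref{sec:exact}. Section~\ref{sec:top} is independent of the analysis. It identifies the homotopy spheres and distinguishes their smooth structures.

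\section{Preliminaries}\label{sec:prelim}

\subsection{Perturbing the cone}

For any $\G$-structure $\varphi$ we write
\[ \psi=*\varphi,\qquad E=*d\varphi-4\varphi,\qquad \D=*d+4\colon\Omega^3\to\Omega^3 . \]
The operator $\D$ is formally self-adjoint, and $d^*\D=4d^*$.

Consider the Cayley form $\Phi=dt\wedge\varphi+\psi$ on $\R\oplus\R^7$. On traceless symmetric matrices, the derivative at $0$ of $h\mapsto(e^h)^*\Phi$ is an isomorphism onto $\Lambda^4_-=\{dt\wedge\gamma-*\gamma\}$. The image of this map is therefore locally a graph over $\Lambda^4_-$. That is, there is a smooth $\G$-equivariant map $\q$, defined near $0\in\Lambda^3$ and satisfying $\q(\gamma)=O(|\gamma|^2)$, such that
\[ \Phi_\gamma=dt\wedge(\varphi+\gamma+\q(\gamma))+*(\varphi-\gamma+\q(\gamma)) \]
is a Cayley form.

\begin{prop}\label{prop:cone}
Let $\varphi$ be a $\G$-structure on a closed connected manifold $M$, and let $\gamma$ be a $C^2$ three-form, pointwise smaller than a universal constant, such that
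\begin{equation}\label{eq:main}
\D\gamma=-E-(\D-8)\q(\gamma).
\end{equation}
Then $M$ carries a nearly parallel $\G$-structure of volume at most $C\operatorname{Vol}(M,\varphi)$. It is invariant under any compact group preserving $\varphi$ and $\gamma$.
\end{prop}

\begin{proof}
Equation \eqref{eq:main} and its codifferential form an overdetermined elliptic system, so $\gamma$ is smooth. The equation says that $d(\varphi+\gamma+\q)=4*(\varphi-\gamma+\q)$. Hence $e^{4t}\Phi_\gamma$ is closed on $\R\times M$. Its metric $\hat g$ is Ricci-flat, and translations in $t$ are homotheties. So $\hat g$ defines a closed, non-exact Einstein--Weyl structure on $\R/\Z\times M$.

By Gauduchon's theorem \cite{Gau}, the conformal class of such a structure contains a metric $g_0$, unique up to scale, with coclosed Lee form, and that form is parallel. (This is applied to $\Spin(7)$-structures in \cite{IPP}.) By uniqueness, $g_0$ is invariant under translations and under the given group. Thus $\hat g=e^{2u}g_0$, where $u-t$ is an invariant function on $M$ and $du$ is parallel. After scaling $g_0$ so that $|du|=1$, this exhibits $\hat g$ as the cone over the graph $\{u=0\}\cong M$. The link of a $\Spin(7)$ cone is nearly parallel. Finally, $\hat g$ is uniformly equivalent to $e^{2t}(dt^2+g_\varphi)$, and comparing balls about the vertex gives the volume bound.
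\end{proof}

\subsection{The Taub--NUT and Atiyah--Hitchin spaces}

Put $\mu(q)=qi\bar q$ for $q\in\HH$. For a nowhere zero function $y$ with values in $\R^3=\operatorname{Im}\HH$, let $H(y)=\{q:\mu(q)=y\}$ be the Hopf bundle, with the right circle action and the standard connection. Right multiplication by $j$ identifies $H(-y)$ with $H(y)^{-1}$.

Let $\kappa\in\Z$ and $\ell>0$. On $H(-y)^\kappa\to\R^3\setminus0$, let $\theta$ be $\ell$ times the connection form, and put
\begin{equation}\label{eq:GH}
V=1+\frac{\kappa\ell}{2|y|},\qquad \omega_\nu=\theta\wedge dy^\nu+V*_3dy^\nu\quad(\nu=1,2,3).
\end{equation}
Then $d\theta=-*_3dV$, so the $\omega_\nu$ are a hyperk\"ahler triple where $V>0$.

For $\kappa=1$ the triple extends over $\HH$ and defines the Taub--NUT space. This carries the closed anti-self-dual form $\zeta=d(V^{-1}\theta)$.

For $\kappa=-4$, divide by the involution induced by $j$. Up to exponentially small errors, the result is the end of the Atiyah--Hitchin space \cite{AH,Fos}. This complete hyperk\"ahler manifold has an $\SO(3)$-action rotating the triple. Equivariantly, it is the unit sphere $S^4\subset\operatorname{Sym}^2_0\R^3$ minus one of the two singular orbits $\R\mathrm P^2$. The line $\R y$ gives the projection of the end onto the deleted orbit.

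The $L^2$ harmonic forms on Taub--NUT space are the multiples of $\zeta$. There are none on the Atiyah--Hitchin space, because the only one on its double cover is anti-invariant \cite{Hit,HHM}.

\begin{lemma}\label{lem:model}
Let $Z$ be either space, and let $\rho\ge1$ be comparable to $|y|$ at infinity. Let $N=(\R\times Z)/\Z$, where the generator translates $\R$ and, for Taub--NUT space, may also act by an element of the circle. Let $\gamma$ be a closed and coclosed $\R^2$-invariant three-form on $\R^2\times N$ with $\int_N\rho^{-2}|\gamma|^2<\infty$. Then $\gamma=0$ in the Atiyah--Hitchin case. In the Taub--NUT case $\gamma=\zeta\wedge\beta$, with $\beta$ a constant one-form on $\R^2\times\R$.
\end{lemma}

\begin{proof}
Let $\chi_R$ be a cut-off at $\rho\approx R$, and let $\partial$ be the derivative along $\R$. Since the metric is locally a product,
\[ \|\chi_R\partial\gamma\|^2\le\|(d+d^*)(\chi_R\gamma)\|^2\le C\int_{\rho\ge R}\rho^{-2}|\gamma|^2\longrightarrow0 . \]
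So $\gamma$ is $\R^3$-invariant, and its components are closed and coclosed forms on $Z$. The Weitzenb\"ock formula on $Z$ has no curvature term except on $\Lambda^2_-$. By the same cut-off argument the other components are parallel, and they vanish because $\int\rho^{-2}=\infty$.

A component $\xi$ in $\Lambda^2_-$ tends to zero at infinity by the mean value inequality. The refined Kato inequality $|\nabla\xi|^2\ge\frac32|d|\xi||^2$ of \cite{Sea} gives $\operatorname{div}\nabla|\xi|^{1/2}\ge-C\rho^{-3}|\xi|^{1/2}$. Both $|y|^{-4/5}$ and $1+|y|^{-1/2}$ are supersolutions near infinity. The maximum principle gives $|\xi|\le C\rho^{-8/5}$, so $\xi\in L^2$.
\end{proof}

\subsection{The round sphere}

On $\HH^2\ni(q_1,q_2)$ take the Cayley form
\[ \Phi=\vol_1+\vol_2-\sum_{u=i,j,k}\omega^1_u\wedge\omega^2_u,\qquad \omega_u=\langle u\,\cdot\,,\cdot\,\rangle , \]
and let $\varphi_S,\psi_S$ be the induced forms on $S^7$. They are invariant under left multiplication by $\Sp(1)$, under the torus $T^2$ acting by $(q_1e^{i\alpha_1},q_2e^{i\alpha_2})$, and under
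\[ \sigma_1(q_1,q_2)=(-q_2j,q_1j),\qquad\sigma_2(q_1,q_2)=(q_2,q_1),\qquad\varrho(q_1,q_2)=(q_1,q_2j). \]
Put
\[ A=\mu(q_1)+\mu(q_2),\qquad B=\mu(q_1)-\mu(q_2),\qquad K_\pm=(q_1i,\pm q_2i). \]
The map $(A,B)$ identifies $S^7/T^2$ with a five-sphere. The involution $\sigma_1$ changes the signs of $A$ and $K_+$, and $\sigma_2$ those of $B$ and $K_-$. The map $\varrho$ exchanges $A$ with $B$, and $K_+$ with $K_-$.

Let $x_\tau=(\cos\tau,\sin\tau)$. For $0<\tau<\pi/2$, the $\Sp(1)\times T^2$-orbit of $x_\tau$ is $O_\tau=\{B=\cos2\tau\,A\}$, a $T^2$-bundle over $S^2$.

\begin{lemma}\label{lem:round}
\begin{enumerate}
\item[(i)] Let $(\tau,K)$ be $(\pi/8,K_+)$ or $(\pi/4,K_-)$. For some $c>0$, the differential of $y=c(B-\cos2\tau\,A)$ is isometric on the normal bundle of $O_\tau$. The dual normal frame satisfies $\psi_S(K,\partial_1,\partial_2,\partial_3)=1$.
\item[(ii)] At $x_\tau$ we have $\varphi_S(K_+,jx_\tau,kx_\tau)=\cos4\tau$.
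\item[(iii)] If $\D\gamma=0$ on $S^7$ and $\gamma$ is invariant under $\Sp(1)$, $T^2$ and $\sigma_2$, then $\gamma=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $\Phi$ gives
\[ \Phi(x_{\tau_0},ix_{\tau_1},jx_{\tau_2},kx_{\tau_3})=\cos(\tau_0+\tau_1+\tau_2+\tau_3). \]
Since $K_\pm=ix_{\pm\tau}$ at $x_\tau$, this proves (ii). With $n=x_{\tau+\pi/2}$, the normal space has orthonormal basis $n,jn,kn$, and
\[ \psi_S(K_\pm,n,jn,kn)=-\sin(3\tau\pm\tau). \]
This equals $-1$ in both cases of (i). The differential $dy$ sends the basis to a positive multiple of the negatively oriented basis $-i,k,-j$, which proves (i).

In (iii), the form $r^3dr\wedge\gamma-r^4*\gamma$ is closed, anti-self-dual and bounded on $\R^8\setminus0$, hence constant. It corresponds to an invariant traceless quadratic form. The $\Sp(1)\times T^2$-invariant quadratic forms are spanned by $|q_1|^2$ and $|q_2|^2$, and $\sigma_2$ exchanges these.
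\end{proof}

\section{The manifolds $M_{a,b}$}\label{sec:manifolds}

Let $a,b$ be coprime odd positive integers, and put
\begin{equation}\label{eq:f}
X=a+3,\quad Y=b+3,\quad m=ab+2a+2b,\quad f=\tfrac12(4ab-a^2-b^2+3a+3b).
\end{equation}
We write $D_n\subset\SO(3)$ for the dihedral group of order $2n$.

\subsection{The construction}

To a point $(q_1,q_2)\in S^7$ we adjoin six quaternions with prescribed values of $\mu$. Each of the eight coordinates is given a weight in $\Z^2$:
\[
\begin{array}{c|cccccc}
&q_1&q_2&p_0&p_\pm&p_0'&p'_\pm\\\hline
\mu&\frac12(A+B)&\frac12(A-B)&A&A/\sqrt2\pm B&B&B/\sqrt2\pm A\\[2pt]
\text{weight}&(a,b)&(a,-b)&(4,0)&(1,0)&(0,4)&(0,1)
\end{array}
\]
The solutions form a closed manifold $P$ with a right $T^8$-action, and at most one coordinate vanishes at each point. The weights define a homomorphism from $T^8$ onto $T=\R^2/2\pi\Z^2$. Let $\overline M$ be the quotient of $P$ by its kernel, and let $\widetilde M\subset\overline M$ be the set where $A\ne0\ne B$. This set is a smooth seven-manifold, because the coordinates that can vanish on it have primitive weights.

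Without the six extra coordinates the same construction gives a lens space $S^7/\Z_{2ab}$. On it the standard generators of $T$ act as
\[ k_1=K_+/2a,\qquad k_2=K_-/2b . \]

Left multiplication induces an $\SO(3)$-action on $\overline M$, since the sum of the weights is even. We lift $\sigma_2$ by
\[ (p_0,p_+,p_-;\,p'_0,p'_+,p'_-)\longmapsto(p_0,p_-,p_+;\,p_0'j,p'_-j,p'_+j), \]
and $\sigma_1$ by the same formula with $p$ and $p'$ exchanged. The squares and the commutator of these lifts lie in the kernel of $T^8\to T$. They therefore generate a group $\Gamma\cong\Z_2^2$, which commutes with $\SO(3)$ and acts freely on $\widetilde M$. The whole construction is symmetric under $\varrho$ together with $a\leftrightarrow b$ and $p\leftrightarrow p'$.

\begin{lemma}\label{lem:end}
The end $B\to0$ of $\widetilde M$ is equivariantly the product of $H(A/|A|)^{2X}=\SO(3)/\Z_X$ with the bundle $H(B)^4$ over a punctured ball. The involution $\sigma_1$ acts by $j$ on the first factor and trivially on the second, and $\sigma_2$ does the opposite.
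\end{lemma}

\begin{proof}
Apart from $H(B)^4$, all bundles extend over $B=0$, and radial parallel transport identifies them with their restrictions. There the lens space is parametrised by $(qe^{it/2b},qe^{-it/2b})$, with $(q,t)\in S^3/\Z_{2a}\times\R/2\pi\Z$. The first circle bundle is therefore $H(A)^{2a+4+1+1}$. The second is the tensor product of $H(B)^4$ with two trivial bundles, the $t$-circle and $H(A)\otimes H(-A)$.

The involution $\sigma_2$ is trivial on the first bundle. The involution $\sigma_1$ shifts $t$ by $b\pi$. It also exchanges the factors of $H(A)\otimes H(-A)$. This changes the sign of the trivialising function $\bar p'_+p'_-\in j\mathbb C$, so it is a further shift by $\pi$. As $b$ is odd, $\sigma_1$ is trivial on the second bundle. Each involution inverts the remaining circle, and is $\SO(3)$-equivariant. It therefore equals $j$ after a constant rotation of that circle.
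\end{proof}

The end of $\widetilde M/\Gamma$ is thus the product of $\SO(3)/D_X$ with a collar of the truncated Atiyah--Hitchin space $Z$. We fill it with $\SO(3)/D_X\times Z$, and likewise fill the end $A\to0$ with $\SO(3)/D_Y\times Z$. The resulting closed $\SO(3)$-manifold is $M=M_{a,b}$.

\begin{lemma}\label{lem:pi1}
The manifold $M$ is simply connected.
\end{lemma}

\begin{proof}
Where no coordinate vanishes, $\widetilde M$ is a $T$-bundle over the complement of eight two-spheres in $S^5$. This base is simply connected, and the circles $(1,0)$ and $(0,1)$ have fixed points in $\widetilde M$. Hence $\pi_1(\widetilde M/\Gamma)=\Gamma$. The circles collapsing at the two singular orbits of $S^4$ are rotations about perpendicular axes. So the meridian of $\R\mathrm P^2\subset Z$ reverses $B$ and represents $\sigma_2$. The other filling kills $\sigma_1$.
\end{proof}

\subsection{The orbit structure}\label{sec:orbits}

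Let $\B=M/\SO(3)$. Outside the two fillings it maps to the strip with coordinates $z=|B|/|A|$ and $\vartheta\in[0,\pi/2]$, the angle between the lines $\R A$ and $\R B$. The fibre is the quotient of a $T$-orbit by the stabiliser of $(A,B)$ in $\SO(3)\times\Gamma$. There are three cases.

\begin{itemize}
\item For $0<\vartheta<\pi/2$, the stabiliser is generated by $\sigma_1\sigma_2$ times the half-turn about $A\times B$. It acts on $T$ as $-1$, with four fixed points. The fibre is a two-sphere.
\item For $\vartheta=\pi/2$, it is generated by $\sigma_2$ times the half-turn about $A$, and $\sigma_1$ times the half-turn about $B$. Since $X$ is even, Lemma~\ref{lem:end} shows that these act as the two coordinate reflections of $T$ for small $z$, and hence for all $z$. The fibre is a square.
\item For $\vartheta=0$, take $A,B\in\R_+i$. Rotation about $i$ acts as the element $w=\frac12\sum\pm(\text{weight})$ of the Lie algebra of $T$, where the signs are those of $\mu/i$. The fibre is an arc or a point. As $z$ passes through $1/\sqrt2$, $1$ and $\sqrt2$, the vector $w$ takes the values
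\begin{equation}\label{eq:w}
w_1=(X,2),\quad w_2=(X-1,2),\quad w_3=(2,Y-1),\quad w_4=(2,Y).
\end{equation}
\end{itemize}

Consider a point where $w$ jumps to $w'$, and let $R$ generate the rotations about $i$. On the vanishing coordinate, $w-R$ and $w'-R$ act by $p\mapsto\frac12(\pm pi-ip)$. Each fixes one complex line and rotates the other at unit speed. Thus
\begin{equation}\label{eq:weights}
\alpha w+\alpha'w'\ \text{ acts as }(\alpha+\alpha')R\text{ on the orbit, and with weights }(\alpha,\alpha')\text{ on the slice.}
\end{equation}
The successive determinants in \eqref{eq:w} are $2,m,2$, so the three jumps have isotropy groups $D_2,D_m,D_2$. Applying \eqref{eq:weights} to $k_1=((b+2)w_2-2w_3)/m$ shows that $\Z_m\subset D_m$ has slice weights
\begin{equation}\label{eq:r}
r\equiv(b+2)/b\equiv-2/a,\qquad r'\equiv-2/b,\qquad r+r'\equiv1\pmod m .
\end{equation}

The fillings contribute $Z/D_X$ and $Z/D_Y$ to $\B$. Each contains one point with the full dihedral isotropy, and slice weights $1$ and $2$ up to sign. Apart from $D_X$, $D_Y$ and $D_m$, every isotropy group is a subgroup of $\Z_2^2$.

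\section{Approximate solutions}\label{sec:approx}

In this section and the next, $a$ is large, $b/a$ lies in a fixed compact subset of $(0,\infty)$, and $\eps=1/a$. The fields $k_1,k_2$ on $S^7$ then have length comparable to $\eps$. Our approximate solution depends on a parameter
\[ s=(s_1,s_2)\in[-\eps^{3/4},\eps^{3/4}]^2 . \]
All constants are independent of $\eps$ and $s$, and all choices are invariant under $\SO(3)\times\Gamma$.

\subsection{The outer region}

Choose a vector field on $S^7$ that is invariant under $\Sp(1)$, $T^2$, $\sigma_1$ and $\sigma_2$, is supported near $O_{\pi/8}\cup O_{3\pi/8}$, and equals $\partial_\tau x_\tau$ at $x_\tau$ for $\tau$ near $\pi/8$. Pull $\varphi_S$ back by its time-$s_1$ flow and by the time-$s_2$ flow of its image under $\varrho$. The result $\varphi_s$ is nearly parallel.

Let $S^\circ\subset S^7$ be the complement of the six orbits on which an extra coordinate vanishes. Over $S^\circ$ the map $P\to S^7$ is a principal $T^6$-bundle with the Hopf connections. Its horizontal spaces project isomorphically to both $TS^7$ and $T\widetilde M$. A $T^2$-invariant form $\alpha$ on $S^\circ$ therefore defines a form $\alpha^\natural$ on an open subset of $\widetilde M$; this is the twist construction of \cite{Swann}. If $F_1,F_2$ are the sums of the Hopf curvatures with the weights in the table, then
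\begin{equation}\label{eq:twist}
d(\alpha^\natural)=(d\alpha+F_1\wedge\iota_{k_1}\alpha+F_2\wedge\iota_{k_2}\alpha)^\natural .
\end{equation}
Away from the six orbits we take $\varphi=\varphi_s^\natural$.

\subsection{The four cores}

Modulo $\Gamma$, four orbits remain. By the symmetry $\varrho$ it suffices to treat
\[ (O,k,\kappa)=(O_{\pi/8},k_1,1)\quad\text{and}\quad(O_{\pi/4},k_2,-4). \]
With $y$ as in Lemma~\ref{lem:round}, the bundle that is singular along $O$ is $H(-y)^\kappa$, and it twists the circle generated by $k$. Let $Z$ be the corresponding Taub--NUT or Atiyah--Hitchin space, with $\ell=|k|$.

Let $\theta$ be the unit covector on $O$ dual to $k$. By Lemma~\ref{lem:round}(i), $k$ and the normal space span a coassociative plane. Hence there is a unique orthonormal coframe $e^1,e^2,e^3$ of $k^\perp\subset TO$ for which $\varphi_S$ is given along $O$ by
\begin{equation}\label{eq:flat}
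\varphi_\infty=e^{123}-\sum_\nu e^\nu\wedge(\theta\wedge dy^\nu+*_3dy^\nu).
\end{equation}
Identify a tube about $O$ equivariantly with $O\times\{|y|<\delta\}$, for a fixed small $\delta$. Let $O'$ be the twist of $O/\Z_{2ab}$ by the five bundles that are smooth there. Radial parallel transport identifies the corresponding region of $\widetilde M$ with part of $O'\times_{S^1}H(-y)^\kappa$. We now let $\theta$ denote the sum of the connection forms of the two factors, scaled by $\ell$. Then \eqref{eq:flat} makes sense on this region, and
\[ \varphi_Z=e^{123}-\sum_\nu e^\nu\wedge\omega_\nu \]
is a smooth $\G$-structure on the corresponding region of $M$, including its core. Here $\omega_\nu$ is the exact triple of $Z$, extended using the connection. In the Atiyah--Hitchin case the connection is trivial and the region is a product, by Lemma~\ref{lem:end}. In the Taub--NUT case the stabiliser $\sigma_1\sigma_2$ acts on $Z$ by $j$, which preserves the triple.

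Fix a large $R_0$. Let $\chi$ be a fixed cut-off function of $|y|/\eps$, equal to $0$ for $|y|\le R_0\eps$ and on the core, and to $1$ for $|y|\ge2R_0\eps$. For $|y|\le\delta/2$ put
\[ \varphi=\varphi_Z+\chi\,(\varphi_s^\natural-\varphi_\infty). \]
On $\delta/2\le|y|\le\delta$, join this to $\varphi_s^\natural$ by cutting off $\varphi_Z-\varphi_\infty$. For small $\eps$ we obtain an $\SO(3)$-invariant $\G$-structure $\varphi$ on $M$, of volume comparable to $\eps^2$.

\subsection{The torsion}

Let $\rho$ be a weight comparable to $\eps$ on the cores, to $|y|$ on the tubes, and to $1$ elsewhere. For tensors, $\alpha=O(F)$ will mean that $|\nabla^l\alpha|\le C_l\rho^{-l}F$ for every $l$. From the construction,
\begin{equation}\label{eq:curv}
\operatorname{Rm}=O(1+\eps\rho^{-3}),\qquad\nabla\varphi=O(\rho^{-1}).
\end{equation}
On a tube, let $d_Z$ be the exterior derivative along $Z$. Let $\fb=O(|s|)$ be the value of $\varphi_s-\varphi_S$ along $O$, extended with coefficients independent of $y$ in the coframe $e^\nu,\theta,dy^\nu$. It vanishes in the Atiyah--Hitchin case. We have $d_Z(\chi\fb)=O(|s|\eps\rho^{-2})$, and we omit this term outside the tubes.

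\begin{lemma}\label{lem:torsion}
We have $d\varphi-4\psi=d_Z(\chi\fb)+O(\eps/\rho)$ and $d\psi=O(\eps/\rho+|s|\eps/\rho^2)$.
\end{lemma}

\begin{proof}
Where $\rho$ is comparable to $1$, both errors are $O(\eps)$ by \eqref{eq:twist}. On a tube, $\varphi_s^\natural-\varphi_\infty=\fb+O(\rho)$, and $d_Z\varphi_Z=d_Z\psi_Z=0$. Moreover $de^\nu$ and the curvature of $\theta$ on $O'$ are $O(1)$. This gives the result where $\rho$ is comparable to $\eps$.

Where $\chi=1$ we have $\varphi=\varphi_s^\natural+(\varphi_Z-\varphi_\infty)$, and the bracket is $O(\eps/\rho)$. The singular part of the curvature term in \eqref{eq:twist} has size $\eps/\rho^2$, so
\begin{align*}
d\varphi_s^\natural&=4\psi_s^\natural+d_Z(\varphi_\infty+\fb)+O(\eps/\rho),\\
d(\varphi_Z-\varphi_\infty)&=-d_Z\varphi_\infty+O(\eps/\rho).
\end{align*}
Taylor expansion of the map $\varphi\mapsto\psi$ gives
\[ \psi=\psi_s^\natural+(\psi_Z-\psi_\infty)+O\big((\rho+|s|)\eps/\rho\big). \]
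Adding the first two formulae proves the first claim. The same cancellation applied to the third formula proves the second.
\end{proof}

\section{Linearisation and compact solutions}\label{sec:exact}

We first solve \eqref{eq:main} modulo two obstructions, one for each Taub--NUT core. We then remove these by choosing $s$. All forms on $M$ are $\SO(3)$-invariant. The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2$ for the volume measure \emph{normalised to have mass one}. A shell $\{r\le\rho\le2r\}$ then has mass comparable to $r^3$.

\subsection{The linear problem}

Define Hilbert spaces $\cH,\cH'$ of three-forms by the norms
\[ \|\gamma\|_{\cH}^2=\sum_{l\le10}\|\rho^{l-1}\nabla^l\gamma\|^2,\qquad
\|\xi\|_{\cH'}^2=\sum_{l\le9}\big(\|\rho^l\nabla^l\xi\|^2+\|\rho^l\nabla^ld^*\xi\|^2\big). \]
The operator $\D\colon\cH\to\cH'$ is uniformly bounded. It is Fredholm of index zero by the Hodge decomposition, since it equals $4$ on closed forms and is a compact perturbation of the isomorphism $*d$ on coexact forms.

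By \eqref{eq:curv}, elliptic estimates and Sobolev inequalities with averaged integrals hold uniformly on balls of radius $c\rho$. No bound on the injectivity radius is needed, as one can lift by the exponential map. For an invariant function, the average over such a ball is controlled by the average over its $\SO(3)$-saturation, which has mass at least $c'\rho^3$. Hence
\begin{gather}
\|\gamma\|_{\cH}\le C(\|\D\gamma\|_{\cH'}+\|\gamma/\rho\|),\label{eq:elliptic}\\
\rho^l|\nabla^l\gamma|\le C\eps^{-1/2}\|\gamma\|_{\cH}\qquad(l\le6).\label{eq:sobolev}
\end{gather}

On each Taub--NUT tube let $\Omega$ be the area form of $S^2=O/T^2$, and put
\[ h_i=*(\chi_0\,\zeta\wedge\Omega)\qquad(i=1,2), \]
where $\chi_0$ cuts off between $|y|=\delta/4$ and $\delta/2$. The involution $\sigma_1\sigma_2$ changes the signs of both $\zeta$ and $\Omega$, so $h_i$ is defined on $M$. For the metric of $\varphi_Z$ we have $*(\zeta\wedge\Omega)=\pm\zeta\wedge\beta_0$, where $\beta_0$ is the unit covector along $T$ orthogonal to $k$. The metric of $\varphi$ differs from that of $\varphi_Z$ by $O(\rho+|s|)$. Therefore
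\[ h_i=O(\eps\rho^{-2}),\qquad d^*h_i=O(\eps\rho^{-2}),\qquad dh_i=O\big(\eps(\rho+|s|)\rho^{-3}\big), \]
and integration gives
\begin{equation}\label{eq:h}
c\eps^{1/2}\le\|h_i\|\le\|h_i\|_{\cH'}\le C\eps^{1/2},\qquad\|\rho\,\D h_i\|\le C\eps .
\end{equation}
Let $\cH_0\subset\cH$ be the codimension-two subspace of forms that are $L^2$-orthogonal to $h_1$ and $h_2$ over the regions $|y|\le R_0\eps$.

\begin{lemma}\label{lem:apriori}
For small $\eps$ and all $\gamma\in\cH_0$ we have $\|\gamma\|_{\cH}\le C\|\D\gamma\|_{\cH'}$.
\end{lemma}

\begin{proof}
The spaces $Z$ have cubic volume growth, so Hardy's inequality gives $\|\gamma/\rho\|\le C(\|\nabla\gamma\|+\|\gamma\|)$. Combine this with the Weitzenb\"ock formula and \eqref{eq:curv}. For a fixed large $R$, the term $\eps\rho^{-3}$ can be absorbed where $\rho\ge R\eps$. We obtain
\begin{equation}\label{eq:garding}
\|\nabla\gamma\|^2+\|\gamma/\rho\|^2\le C\Big(\|\D\gamma\|^2+\|d^*\gamma\|^2+\|\gamma\|^2+\int_{\rho\le R\eps}\rho^{-2}|\gamma|^2\Big).
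\end{equation}
Suppose that the lemma fails. By \eqref{eq:elliptic} there is then a sequence with $\eps\to0$ for which the left side of \eqref{eq:garding} equals $1$, while $\|\D\gamma\|+\|d^*\gamma\|\to0$. We show that the last two terms also tend to zero along a subsequence, which is a contradiction.

\emph{The outer limit.} Trivialise the six Hopf bundles over small open subsets of $S^\circ/T^2$. This identifies pieces of $\widetilde M$ with pieces of $S^7/\Z_{2ab}$, and the lift of $\varphi$ to $S^7$ converges to $\varphi_S$. The lifts of $\gamma$ are locally bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^2$. The limits are $T^2$-invariant, because the groups $\Z_{2ab}$ become dense in $T^2$. Since $|k_1|,|k_2|\to0$, changes of trivialisation lift to maps converging to the identity. The limits therefore patch to a form $\gamma_\infty$ on $S^\circ$, invariant under $\Sp(1)$, $T^2$ and $\sigma_2$, with $\D\gamma_\infty=0$.

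The quotient of $\gamma_\infty$ by the distance to $S^7\setminus S^\circ$ is in $L^2$. Cutting off shows that the equation holds weakly on all of $S^7$. Thus $\gamma_\infty$ is coclosed and smooth, and it vanishes by Lemma~\ref{lem:round}(iii). As $\int_{\rho\le r}|\gamma|^2\le r^2$ for every $r$, it follows that $\|\gamma\|\to0$.

\emph{The inner limits.} Up to a double cover, each core region fibres over $S^2$. After the metric is multiplied by $\eps^{-2}$, a subsequence converges to a space $\R^2\times N$ as in Lemma~\ref{lem:model}. Multiply the components of $\gamma$ in orthonormal frames by $\eps^{1/2}$. The resulting forms are locally bounded in $H^1$. A subsequence converges locally in $L^2$ to a closed and coclosed form $\gamma_\infty$ with $\int_N\rho^{-2}|\gamma_\infty|^2<\infty$. The rescaled Killing fields of $\SO(3)$ converge to the translations of $\R^2$, so $\gamma_\infty$ is $\R^2$-invariant.

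By Lemma~\ref{lem:model}, $\gamma_\infty$ is zero or of the form $\zeta\wedge\beta$. In the second case, pair $\gamma$ with $\zeta\wedge\beta'$, for $\beta'\in T^*S^2$, over the fibres of $\{|y|\le R_0\eps\}\to S^2$. This defines an invariant vector field on $S^2$, which must vanish. So $\beta$ is a multiple of $\beta_0$, and the condition $\gamma\in\cH_0$ forces $\beta=0$. Hence the last term of \eqref{eq:garding} tends to zero.
\end{proof}

\begin{prop}\label{prop:linear}
For small $\eps$ and each $\xi\in\cH'$ there are unique $\gamma\in\cH_0$ and $\lambda\in\R^2$ with $\D\gamma=\xi+\lambda_1h_1+\lambda_2h_2$. Moreover $\|\gamma\|_{\cH}\le C\|\xi\|_{\cH'}$.
\end{prop}

\begin{proof}
Any solution satisfies $\lambda_i\|h_i\|^2=\langle\gamma,\D h_i\rangle-\langle\xi,h_i\rangle$. By \eqref{eq:h},
\[ \|\lambda_ih_i\|_{\cH'}\le C(\eps^{1/2}\|\gamma\|_{\cH}+\|\xi\|). \]
Lemma~\ref{lem:apriori} now gives the estimate and uniqueness. Existence follows because the problem has index zero.
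\end{proof}

\subsection{The nonlinear problem}

\begin{thm}\label{thm:existence}
If $b/a$ lies in a fixed compact subset of $(0,\infty)$ and $a$ is sufficiently large, then $M_{a,b}$ carries an $\SO(3)$-invariant proper nearly parallel $\G$-structure of volume $O(a^{-2})$.
\end{thm}

\begin{proof}
Since $d^*E=-4d^*\varphi$, Lemma~\ref{lem:torsion} gives
\[ \|E\|_{\cH'}\le C(\eps+|s|\eps^{1/2})\le C\eps . \]
By \eqref{eq:sobolev} and the Leibniz rule,
\[ \|\q(\gamma)-\q(\gamma')\|_{\cH}\le C\eps^{-1/2}(\|\gamma\|_{\cH}+\|\gamma'\|_{\cH})\|\gamma-\gamma'\|_{\cH} \]
on a ball of radius $c\eps^{1/2}$. Proposition~\ref{prop:linear} and the contraction principle therefore give a solution of
\[ \D\gamma=-E-(\D-8)\q(\gamma)+\lambda_1h_1+\lambda_2h_2 \]
with $\|\gamma\|_{\cH}\le C\eps$ and $|\gamma|\le C\eps^{1/2}$. It depends continuously on $s$.

Pairing with $h_i$ and using \eqref{eq:h}, we find
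\[ \lambda_i\|h_i\|^2=\langle E,h_i\rangle+\langle\gamma+\q(\gamma),\D h_i\rangle-8\langle\q(\gamma),h_i\rangle=\langle E,h_i\rangle+O(\eps^2). \]
The term $O(\eps/\rho)$ of Lemma~\ref{lem:torsion} contributes $O(\eps^2|\log\eps|)$ to $\langle E,h_i\rangle$. In the remaining term we replace $h_i$ by $\pm\zeta\wedge\beta_0$ and restrict to $|y|\le\delta/4$, at a cost of $O(|s|\eps^2|\log\eps|+|s|^2\eps)$. What is left is
\[ \pm\frac1{\operatorname{Vol}(M)}\int_{|y|\le\delta/4}d_Z(\chi\fb)\wedge\zeta\wedge\beta_0 . \]
Only the part $\Omega\wedge(\fb_0\theta+\sum\fb_\nu dy^\nu)$ of $\fb$ contributes. Orienting $S^2$ by $jx_\tau,kx_\tau$, Lemma~\ref{lem:round}(ii) gives
\[ \fb_0=\cos4(\pi/8+s_i)=-\sin4s_i . \]
Apply Stokes' theorem on $Z$. On a level set of $|y|$ we have $\zeta=V^{-1}d\theta$. So the terms $dy^\nu$ contribute nothing, while $|\int\theta\wedge\zeta|=(2\pi\ell)^2/V$. The circle in the direction $\beta_0$ has length comparable to $\eps$, and $\operatorname{Vol}(M)$ is comparable to $\eps^2$. Altogether,
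\[ \lambda_i\|h_i\|^2=c_i\,\eps\sin4s_i+O(\eps^2|\log\eps|), \]
where $c_i$ is bounded away from zero and its sign does not depend on $s$.

For small $\eps$, the function $\lambda_i$ therefore has opposite signs on the two faces $s_i=\pm\eps^{3/4}$. By the Poincar\'e--Miranda theorem, $\lambda_1=\lambda_2=0$ for some $s$. Proposition~\ref{prop:cone} then gives an invariant nearly parallel structure of volume $O(\eps^2)$.

It remains to find the holonomy. The manifold is simply connected, and its volume is too small for it to be round. Suppose that the cone has holonomy $\SU(4)$ or $\Sp(2)$. The parallel sections of $\Lambda^2_7$ then form a space of dimension one or two, on which $\SO(3)$ acts trivially. Contracting one of them with the radial field gives a nowhere vanishing invariant vector field on $M$. But the isotropy group $D_X$ fixes no non-zero vector in $\mathfrak{so}(3)$ or in its slice. As in \cite{SS}, this contradiction shows that the structure is proper.
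\end{proof}

\section{Homotopy spheres and their smooth structures}\label{sec:top}

We now study $M$ through its orbit space $\B$, using the description in Section~\ref{sec:orbits}.

\subsection{The orbit space}

Let $\Pi\in\mathbb Q$ be the Pontryagin number of the orbibundle $M\times_{\SO(3)}\R^3\to\B$.

\begin{lemma}\label{lem:base}
The space $\B$ has the integral cohomology of $S^4$. For a suitable orientation, the slice weights at the points with isotropy $D_X,D_Y,D_m$ are $(1,2),(1,2),(r,r')$, and
\[ \Pi=\frac f{2XYm},\qquad p_1[\B]=-1+\frac5{4X}+\frac5{4Y}-\frac{X+Y-2}{4m}. \]
\end{lemma}

\begin{proof}
Collapsing the contractible fibres over $\vartheta=0$ and $\vartheta=\pi/2$ turns the part of $\B$ over the strip into $\R\times S^3$. The filling $Z/D_X$ retracts onto the triangle $\R\mathrm P^2/D_X$, and likewise for $Y$. This proves the first claim.

The torus $T$ acts on the closed orbifold $\overline\B=\overline M/\SO(3)$ with eight fixed points. Put $w_0=(X,-2)$ and $w_5=(-2,Y)$. The fixed points correspond to the pairs $(w_l,w_{l+1})$, whose determinants $\Delta$ are $4X,2,m,2,4Y$. The three middle pairs occur twice each. All the determinants are positive, so \eqref{eq:weights} gives the oriented weights for one orientation of $\overline\B$. The localisation formula gives
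\begin{align*}
p_1[\overline\B]&=\sum\frac{\alpha^2+\alpha'^2}{\Delta\alpha\alpha'}=-4+\frac1{2X}+\frac1{2Y}-\frac{X+Y-2}m,\\
\Pi[\overline\B]&=\sum\frac{(\alpha+\alpha')^2}{\Delta\alpha\alpha'}=\frac1X+\frac1Y-\frac{X+Y-6}m=\frac{2f}{XYm}.
\end{align*}
To obtain $\B$ from $\overline\B/\Gamma$ we replace the cones $(\HH/Q_8)/D_n$ by $Z/D_n$, for $n=X,Y$. The $\SO(3)$-bundle is flat on both pieces, so $\Pi=\frac14\Pi[\overline\B]$.

The union of $Z$ with the reversed cone $\HH/Q_8$ is a closed orbifold, on which $\SO(2)$ has two fixed points. One is the vertex, with weights $(\frac12,-\frac12)$ and local group of order $8$. The other has weights $(1,\pm2)$. Localising the class $1$ shows that the sign is $+$. Localising $p_1$ then gives $\frac52-\frac14=\frac94$. Hence $p_1[\B]=\frac14p_1[\overline\B]+\frac9{8X}+\frac9{8Y}$.
\end{proof}

Let $\Sigma$ be the space of pairs $(x,g)$, with $g\in\SO(3)$ a half-turn fixing $x\in M$, modulo $\SO(3)$. The fibre of the projection $\pi\colon\Sigma\to\B$ is the set of conjugacy classes of involutions in the isotropy group. Let $C\subset\B$ be the locus where the isotropy group contains $\Z_2^2$.

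\begin{lemma}\label{lem:disc}
The space $\Sigma$ is a closed disc, and $C$ is a circle.
\end{lemma}

\begin{proof}
Over the strip, truncated at both ends, $\Sigma$ consists of seven discs.
\begin{enumerate}
\item[(a)] Half-turns about axes perpendicular to $A$ and $B$ give four sheets, indexed by $\F^2$. Along $\vartheta=0$, two sheets are joined where their indices differ by the reduction of $w$ modulo $2$. The vectors $w_1,w_4$ are even, while $w_2\equiv(1,0)$ and $w_3\equiv(0,1)$. So the sheets are joined cyclically around $z=1$ and form one disc.
\item[(b)] At $\vartheta=\pi/2$ the sides of the square give four strips. Two have axis $A$ and two have axis $B$.
\item[(c)] At $\vartheta=0$, the half-turn about $A$ gives one disc over $z\le1/\sqrt2$ and one over $z\ge\sqrt2$.
\end{enumerate}

A half-turn fixes a two-sphere in $S^4$, which meets the deleted $\R\mathrm P^2$ in a pole and a circle of latitude. Its fixed set in $Z$ is thus the union of a disc and an annulus. At one end of the annulus $y$ is parallel to the axis, and at the other it is perpendicular. The centraliser in $D_X$ acts on the sphere as a reflection group fixing the poles. So each of the three classes of involutions in $D_X$ contributes to $\Sigma$ a half-disc attached along one arc, and a band attached along two.

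At the end $B\to0$, the band of the central class joins a disc (c) to a strip with axis $A$. The other two bands join the two strips with axis $B$ to the disc (a). At the end $A\to0$ the roles of $A$ and $B$ are exchanged. The seven discs are therefore connected by six bands, and $\Sigma$ is a disc.

The set $C=\pi(\partial\Sigma)$ is connected. It is a one-manifold at points with isotropy $\Z_2^2$, where the slice has a fixed line. At the points with isotropy $D_X$ or $D_Y$ it consists of the two walls of a chamber in the plane of weight $2$. Hence it is a circle.
\end{proof}

\begin{prop}\label{prop:sphere}
If $f=1$, then $M_{a,b}$ is a homotopy sphere.
\end{prop}

\begin{proof}
Write $G=\SO(3)$. We use the Leray spectral sequence of the map from the Borel construction to $\B$. Its coefficient sheaves $\mathcal L^l$ have as stalks the cohomology groups $H^l$ of the isotropy groups.

First take coefficients in $\Z[\frac12]$. Then $\mathcal L^1=\mathcal L^2=\mathcal L^3=0$. The sheaf $\mathcal L^4$ is supported at three points, with stalks whose orders are the odd parts of $X,Y,m$. So $H^l_G(M)=0$ for $0<l<4$, and $H^4_G(M)$ contains $H^4(\B)$ with index the odd part of $XYm$. The Gysin sequence gives $H^1(M)=H^2(M)=H^3(M)=0$. It also shows that $H^4(M)$ is the quotient of $H^4_G(M)$ by the Pontryagin class. The order of this quotient is the odd part of $XYm\,\Pi=\frac12$, so it is trivial.

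Now take coefficients in $\F$. We have $f\equiv(X+Y)/2\pmod2$, so exactly one of $X,Y$ is divisible by $4$. Let $o\in C$ be the corresponding point. Restriction to involutions defines maps $\mathcal L^l\to\pi_*\F$. We read off their properties from the cohomology of the dihedral groups, and apply Lemma~\ref{lem:disc}.
\begin{itemize}
\item For $l=1$ the map is injective, and its cokernel is the constant sheaf on $C$. The projection to the cokernel is the sum of the three values, except at $o$, where it is the value at the central involution. It maps $H^0(\Sigma)$ isomorphically to $H^0(C)$. Hence $H^0(\mathcal L^1)=H^1(\mathcal L^1)=0$ and $H^2(\mathcal L^1)=\F$.
\item For $l=2$ the map is an isomorphism. Hence $H^0(\mathcal L^2)=\F$ and $H^1(\mathcal L^2)=0$.
\item A global section of $\mathcal L^3$ gives a constant function on $\Sigma$. The constant is zero, because the central involution at $o$ lies in a subgroup $\Z_4$. The only non-zero class in $H^3(\Z_2^2)$ vanishing on every involution is the Stiefel--Whitney class $\mathrm w_3$. Now $C\setminus o$ is connected, and the cohomology of a dihedral group is detected on its elementary abelian subgroups. So $H^0(\mathcal L^3)$ is spanned by $\mathrm w_3$.
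\end{itemize}

The generator of $H^4(\B)$ pulls back to twice the Thom class of an orbit with isotropy $\Z_2$, so it vanishes in $H^4_G(M;\F)$. Since $\mathrm w_3$ survives, the only differential that can kill it is the one from $H^2(\mathcal L^1)$. It follows that $H^l(BG)\to H^l_G(M)$ is an isomorphism for $l\le3$. It is injective for $l=4$, as one sees by restricting to an isotropy group $\Z_2$. The Serre sequence over $BG$ now gives $H^l(M;\F)=0$ for $1\le l\le3$.

Poincar\'e duality and Lemma~\ref{lem:pi1} complete the proof.
\end{proof}

\subsection{A sequence of solutions}

Define integer matrices
\[ U_1=\mat{15}{8}{-2}{-1},\qquad U_2=\mat{-1}{-4}{4}{15},\qquad R_n=\mat{a}{b}{c}{d}=U_1^n\mat{1}{7}{0}{1}U_2^n . \]
The map $R\mapsto U_1RU_2$ preserves the linear functions $a+2d$ and $4a-b+2c$. So $2d=3-a$ and $2c=b-4a-3$ for every $n$. It follows that $a,b$ are odd and coprime, and that
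\[ f=ad-bc=1 . \]
Explicitly, the step from $n$ to $n+1$ is
\[ (a,b)\longmapsto(-15a+56b+60,\ -56a+209b+228). \]
The sequence begins $(1,7),(437,1635)$ and tends to infinity, with $b/a\to2+\sqrt3$. Let $M_n$ be the corresponding homotopy sphere.

Both $U_1$ and $U_2$ have trace $14$, so $U_1^2\equiv U_2^2\equiv-1\pmod7$. Thus for even $n$,
\begin{equation}\label{eq:mod7}
(a,b)\equiv(1,0),\qquad(X,Y,m)\equiv(4,3,2)\pmod7 .
\end{equation}
By \eqref{eq:r}, integer representatives of $r$ and $r'$ are given by
\begin{equation}\label{eq:columns}
\binom m{-r}=R_n\binom{b+2}2,\qquad\binom m{r'}=R_n\binom2{a+2}.
\end{equation}

\subsection{The Milnor invariant}

For coprime $h,k$ with $k\ne0$, consider the generalised Dedekind sum
\[ \mathcal C(h,k)=\frac1k\sum_{l=1}^{|k|-1}\cot\frac{\pi l}k\,\csc^2\frac{\pi l}k\,\cot\frac{\pi hl}k . \]
Congruences below are between rational numbers with denominators prime to $7$.

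\begin{lemma}\label{lem:milnor}
For even $n$ and a suitable orientation, the Milnor invariant of $M_n$ is congruent modulo $7$ to $\mathcal C(r,m)+\mathcal C(r',m)$ plus a constant independent of $n$.
\end{lemma}

\begin{proof}
The orbifold $W=M\times_{\SO(2)}D^2$ has boundary $M$. Close it up with a parallelisable manifold $W_0$ to obtain $\widehat W$. The zero section $M/\SO(2)$ is an $S^2$-orbibundle over $\B$, whose vertical tangent bundle is isomorphic to the disc bundle. If $e$ is their Euler class, then $e^2$ spans $H^4(W;\mathbb Q)$ and has self-intersection $2\Pi>0$. Also $p_1(W)=p_1(\B)+2e^2$. Thus
\[ \operatorname{sign}\widehat W=1+\operatorname{sign}W_0,\qquad p_1^2[\widehat W]=\frac{(2XYm\,p_1[\B]+2)^2}{XYm}. \]

Kawasaki's theorem \cite{Kaw} expresses the signature as $\frac1{45}(7p_2-p_1^2)[\widehat W]$ plus the $G$-signature contributions of the singular strata. The number $p_2[\widehat W]$ is $7$-integral, because by \eqref{eq:mod7} all local groups have order prime to $7$. The fixed set of the involution has dimension $2$ and codimension $6$. Its integrand is a multiple of the normal Euler class, so it contributes nothing.

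The other elements fix three isolated points. By Lemma~\ref{lem:base} their weights are $(1,1,1,2)$, $(1,1,1,2)$ and $(1,1,r,r')$. The first contributes
\[ \frac1X\sum_{\substack{0<l<X\\2l\ne X}}\cot^3\frac{\pi l}X\cot\frac{2\pi l}X=\frac{(X-1)(X-2)(X-4)(X+7)}{90X}, \]
and the second contributes the same expression in $Y$.

For the third, let $\phi$ run over $\pi l/m$ with $0<l<m$. Since $r+r'\equiv1$, we have $\cot r\phi\cot r'\phi=1+\cot\phi\,(\cot r\phi+\cot r'\phi)$. The contribution is therefore
\[ \frac1m\sum\cot^2\phi\cot r\phi\cot r'\phi=\mathcal C(r,m)+\mathcal C(r',m)+\frac{m^2-1}{3m}-\frac1m\sum\cot r\phi\cot r'\phi . \]
By \eqref{eq:r} and three-term Dedekind reciprocity for $(m,b+2,2)$ \cite{Zag}, the last term, with its sign, equals $(X+Y-2)(m+1)/6m-2$.

By \eqref{eq:mod7}, every term other than the two sums $\mathcal C$ is constant modulo $7$. Since $8\equiv1$, the Milnor invariant of $\partial W_0$ is the residue of $\operatorname{sign}W_0$.
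\end{proof}

The remaining calculation uses the classical cocycle property of these sums; compare \cite{Apo}.

\begin{lemma}\label{lem:dedekind}
For $n=2l$ we have $45\big(\mathcal C(r,m)+\mathcal C(r',m)\big)\equiv l+\mathrm{const}\pmod7$.
\end{lemma}

\begin{proof}
The sum $\mathcal C(h,k)$ is odd in each variable and $k$-periodic in $h$. Summing the residues of $\cot z\,\csc^2z\,\cot hz\,\cot kz$ gives
\[ \mathcal C(h,k)+\mathcal C(k,h)=\frac{h^4+k^4-5h^2k^2+3}{45hk}. \]
For $g=\mat{k}{k'}{h}{h'}\in\mathrm{SL}_2(\Z)$ put
\[ \Psi(g)=45\,\mathcal C(h,k)-\frac{h^3-3k'}k\quad\text{if }k\ne0,\qquad\Psi(g)=3hh'\quad\text{if }k=0 . \]
For the generators $L=\mat1011$ and $S=\mat0{-1}10$, periodicity and reciprocity become
\[ \Psi(Lg)-\Psi(g)=-(3h^2+3hk+k^2),\qquad\Psi(Sg)-\Psi(g)=5hk . \]
Hence for every $U\in\mathrm{SL}_2(\Z)$, the difference $\Psi(Ug)-\Psi(g)$ is an integral quadratic form $P_U(v)$ in the first column $v=(k,h)$ of $g$. These forms satisfy
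\[ P_{UU'}(v)=P_U(U'v)+P_{U'}(v). \]
Modulo $7$, the map $U\mapsto P_U$ is thus additive on matrices congruent to $\pm1$. It vanishes on $L^7$, and so also on the transpose of $L^7$, which is conjugate to $L^{-7}$.

We have $U_1=SL^8SL^2$ and $U_2=(L^{-4}S)^2$. Modulo $7$ this gives
\begin{align*}
P_{U_1}&\equiv4k^2+5h^2,&P_{U_1^2}&\equiv0,\\
P_{L^{-4}S}&\equiv5k^2+4hk+h^2,&P_{U_2^2}&\equiv-(k^2+4hk+h^2).
\end{align*}
By \eqref{eq:mod7}, the columns $(b+2,2)$ and $(2,a+2)$ are the images of $(9,2)$ and $(2,3)$ under powers of the transpose of $L^7$ and of $L^7$, respectively. The form $k^2+4hk+h^2$ takes the values $3$ and $2$ modulo $7$ on $(9,2)$ and $(2,3)$. Also $R_n\equiv1$, so the terms $(h^3-3k')/k$ are constant modulo $7$. From \eqref{eq:columns} we obtain
\[ 45\,\mathcal C(-r,m)\equiv\mathrm{const}-3l,\qquad45\,\mathcal C(r',m)\equiv\mathrm{const}-2l . \]
Subtracting the first congruence from the second proves the lemma.
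\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Every element of $\Z/7$ is the Milnor invariant of a homotopy seven-sphere carrying infinitely many proper nearly parallel $\G$-structures with pairwise non-homothetic metrics. In particular, at least three pairwise non-diffeomorphic exotic spheres have this property.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:milnor} and~\ref{lem:dedekind}, each residue is the Milnor invariant of infinitely many $M_n$. Only four oriented homotopy spheres have a given Milnor invariant, so one of them occurs infinitely often. Theorem~\ref{thm:existence} provides it with proper nearly parallel structures whose volumes tend to zero. All of them have $\operatorname{Ric}=6g$, so those with different volumes are not homothetic. Reversing the orientation changes the sign of the invariant. Hence the residues $1,2,3$ give three different exotic spheres.
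\end{proof}

We have not determined the class of $M_n$ modulo $4$. The theorem therefore does not single out the spheres within each residue class, and it makes no assertion about the standard $S^7$. The conjecture of \cite{SS}, which concerns the larger symmetry group $\SO(4)$, is not affected.

\end{document}
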